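\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\eps{\varepsilon}

\title{On the Calabi-Yau Equation on Almost K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a priori estimates for the Calabi-Yau equation with respect to a non integrable almost complex structure. They were conjectured by Donaldson in dimension $4$, and proved by Tosatti, Weinkove and Yau in all dimensions under additional assumptions. We show that they fail on every compact symplectic manifold of dimension at least $6$: for a suitable compatible almost complex structure, there is an unbounded sequence of cohomologous almost K\"ahler forms whose volume forms converge smoothly to a volume form. In dimension $4$, we construct examples showing that the estimates cannot be uniform as the volume form degenerates, and cannot depend on the almost complex structure only through its $W^{1,p}$ norms.
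\end{abstract}
\maketitle

\section{Introduction}
On a compact K\"ahler manifold $(M,J,\Omega)$ of real dimension $2n$, the K\"ahler forms in a given class are parameterized by their volume forms. Indeed, by Yau's theorem \cite{Y}, for every volume form $\sigma$ with $\int_M\sigma=\int_M\Omega^n$ there is a unique K\"ahler form $\omega$ solving the {\em Calabi-Yau equation}
\begin{equation}\label{CY}
\omega^n=\sigma,\qquad [\omega]=[\Omega].
\end{equation}
The main step of the proof is an a priori bound for $\omega$ in terms of $\sigma$.

If $J$ is only an almost complex structure, one looks for a solution of \eqref{CY} among the {\em almost K\"ahler forms}, that is, the symplectic forms compatible with $J$. In \cite{Do} Donaldson proposed that Yau's estimates survive in this setting. We state this as in \cite[Conjecture 1.1]{TWY}.
\vskip.1truecm\noindent
{\bf Conjecture.} {\em Let $J$ be an almost complex structure on a compact $4$-manifold, tamed by a symplectic form $\Omega$. Then an almost K\"ahler form solving \eqref{CY} satisfies $\mathcal{C}^\infty$ bounds depending only on $\Omega$, $J$ and $\sigma$.}
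\vskip.1truecm\noindent
The solution is unique, so the point of the statement is that the bounds are uniform when the data vary in a $\mathcal{C}^\infty$-compact set.

Donaldson linked the conjecture to the question of whether tamed almost complex structures on compact $4$-manifolds are almost K\"ahler. That question led Li and Zhang \cite{LZ} to the $J$-invariant and $J$-anti-invariant cohomology groups, see also \cite{DLZ}, and has recently been answered in \cite{OAI} by a method which does not use \eqref{CY}. When the anti-invariant cohomology has dimension $h^-_J=b^+-1$, the linearization of \eqref{CY} is invertible, and the conjecture implies the full analogue of Yau's theorem.

Weinkove \cite{W} obtained the estimates when the Nijenhuis tensor is small, and various cases with symmetry are treated in \cite{TW,FLSV,BFV}. The general theory is not specific to dimension $4$. Although \eqref{CY} is overdetermined for $n>2$, Tosatti, Weinkove and Yau \cite{TWY} proved in every dimension that the estimates follow from a bound on an exponential integral of a scalar potential. They established this bound under a curvature condition, which holds near the Fubini-Study structure on $\C P^n$. Guo and Phong \cite{GP} later reduced the problem to an $L^1$ bound on the potential. These results leave the following
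\vskip.1truecm\noindent
{\bf Question.} {\em Do Yau's a priori estimates hold on all compact almost K\"ahler manifolds?}
\vskip.1truecm\noindent
For two different extensions of Yau's equation, in which the unknown form is not required to be $J$-invariant, respectively closed, see \cite{De} and \cite{CTW}.

Hind and Tomassini \cite{HT} tested the role of the dimension in a conjecture on anti-invariant cohomology by means of explicit almost complex structures. Here we do the same for Donaldson's conjecture. The answer to the Question turns out to be negative, on every manifold of dimension greater than $4$ (see Theorem \ref{main}).
\vskip.1truecm\noindent
{\bf Theorem.} {\em Let $(M,\Omega)$ be any compact symplectic manifold of dimension $2n\geq 6$. There exist a smooth almost complex structure $J$ compatible with $\Omega$, and $J$-compatible symplectic forms $\omega_i\in[\Omega]$, with the following properties.
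\begin{itemize}
\item $\omega_i^n$ converges in $\mathcal{C}^\infty$ to a smooth positive volume form $\sigma$;
\item $\Vert\omega_i\Vert_{\mathcal{C}^0}\to\infty$;
\item no $J$-compatible symplectic form in $[\Omega]$ has volume form $\sigma$.
\end{itemize}}
\vskip.1truecm\noindent
The structure $J$ can be obtained by changing any given compatible structure inside an arbitrarily small ball. Thus the estimates fail for a compactly supported modification of any K\"ahler structure of complex dimension at least $3$, for instance on $\C P^3$ or on a flat torus.

In dimension $4$ we do not decide the conjecture as stated above. We show that two natural strengthenings of it are false (see Propositions \ref{degenerate} and \ref{sobolev}).
\vskip.1truecm\noindent
{\bf Theorem.} {\em There are compact symplectic $4$-manifolds $(M,\Omega)$ carrying unbounded families of almost K\"ahler solutions of \eqref{CY} in each of the following situations.
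\begin{itemize}
\item $J$ is fixed, and the volume forms converge in $\mathcal{C}^\infty$ to a non negative form;
\item the volume form is fixed, and the almost complex structures converge in $W^{1,p}$, for all $p<\infty$, to one which is tamed by $\Omega$.
\end{itemize}}
\vskip.1truecm\noindent
On a K\"ahler surface the first situation is excluded by a theorem of B\l ocki \cite{B}.

The idea is the following. Local solutions of Monge-Amp\`ere equations can be singular, as in Pogorelov's example \cite{P}, whose complex version degenerates along a holomorphic curve. This cannot happen along a compact curve, since its area is fixed by $[\Omega]$. We use instead the leaves of the weak unstable foliation of an Anosov flow. They fill a compact manifold on which their area form is exact, so cohomology does not prevent them from collapsing. Near this manifold we construct an almost complex structure for which \eqref{CY} reduces to a scalar equation with a comparison principle, and a barrier of Pogorelov type forces the collapse. The underlying symplectic form comes from the examples of Geiges \cite{Ge} and Mitsumatsu \cite{Mi}, which follow McDuff \cite{Mc}. Gromov's $h$-principle then places the whole model in a Darboux ball.

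\section{Almost K\"ahler forms}\label{preliminaries}
Let $J$ be an almost complex structure on a manifold $M$ of dimension $2n$. A real $2$-form $\omega$ {\em tames} $J$ if $\omega(X,JX)>0$ for all $X\neq 0$. It is {\em compatible} with $J$ if, in addition, it is $J$-{\em invariant}, i.e., $\omega(J\cdot,J\cdot)=\omega$.

Suppose that $\varphi^a=e^a+if^a$, $0\leq a\leq n-1$, is a $(1,0)$-coframe, with $e^a,f^a$ real, and let
\begin{equation}\label{matrix}
\omega=\sum_{a,b}G_{ab}\,e^a\wedge f^b
\end{equation}
for a real matrix $G$. Then $\omega$ is $J$-invariant if and only if $G$ is symmetric, and it tames $J$ if and only if the symmetric part of $G$ is positive definite. Moreover
$$
\omega^n=n!\,\det G\;dV,\qquad dV=e^0\wedge f^0\wedge\cdots\wedge e^{n-1}\wedge f^{n-1}.
$$

The next lemma is a form of the usual uniqueness statement for \eqref{CY}.
\begin{lemma}\label{stability}
Let $M$ be compact and let $\omega,\omega_1,\omega_2,\ldots$ be cohomologous $J$-compatible symplectic forms. If $\omega_i^n/\omega^n\to 1$ uniformly, then $\omega_i\to\omega$ in $L^1$.
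\end{lemma}
\begin{proof}
Let $\nu_1,\ldots,\nu_n>0$ be the eigenvalues of $\omega_i$ with respect to $\omega$. Since $\int_M\omega_i\wedge\omega^{n-1}=\int_M\omega^n$, we have
$$
\int_M\sum_{a}(\nu_a-1-\log\nu_a)\,\omega^n=-\int_M\log\frac{\omega_i^n}{\omega^n}\;\omega^n\longrightarrow 0.
$$
The function $\nu-1-\log\nu$ is bounded below by a positive multiple of $\min\{|\nu-1|,|\nu-1|^2\}$, and the claim follows.
\end{proof}

Besides standard elliptic theory \cite{GT}, the proof of the main theorem relies on two known results. The first is Savin's theorem on small solutions. We fix a H\"older exponent $\alpha\in(0,1)$.
\begin{theorem}[{\cite[Theorem 1.1]{S}}]\label{savin}
Let $D\subset\R^k$ be a closed ball and let $F(R,p,z,y)$, $y\in D$, be a continuous function, non decreasing in the symmetric matrix $R$. Assume that $F(0,0,0,y)=0$, and that $F$ is smooth and uniformly elliptic for $(R,p,z)$ near $0$. Then for every $\delta>0$ there is $\rho>0$ such that any $\mathcal{C}^2$ solution of $F(D^2w,\nabla w,w,y)=0$ with $|w|\leq\rho$ on $D$ has $\mathcal{C}^{2,\alpha}$ norm at most $\delta$ on the concentric ball of half the radius.
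\end{theorem}
The second is a case of Gromov's $h$-principle for symplectic embeddings of open manifolds. Symplectic embeddings are always meant to preserve the symplectic forms.
\begin{theorem}[{\cite[3.4.2]{Gr}, \cite[Theorem 12.1.1]{EM}}]\label{gromov}
Let $V$ be an open manifold with an exact symplectic form, $\dim V\leq 2m-2$, and let $\iota:V\to\R^{2m}$ be a smooth embedding. Assume that $d\iota$ is homotopic, through injective bundle maps, to a bundle map preserving the symplectic forms. Then $V$ embeds symplectically in the standard $\R^{2m}$.
\end{theorem}

\section{Closed $J$-invariant forms and a Monge-Amp\`ere equation}\label{model}
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $e^{\pm\ell}$, and let $(\theta,x_1)$ be linear coordinates on $\R^2$ in which $A$ is diagonal. Denote by $\Sigma$ the compact $3$-manifold obtained from $\R\times\R^2/\Z^2$ by the identification
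$$
(s,\theta,x_1)\sim(s-\ell,e^{\ell}\theta,e^{-\ell}x_1).
$$
The forms $ds$, $\eta=e^sd\theta$ and $\xi_1=e^{-s}dx_1$ are a global coframe on $\Sigma$. Set $k=n-1$ and $Y=\Sigma\times\T^{k-1}$, and let $\xi_j=dx_j$, $2\leq j\leq k$, be the standard coframe on the torus. Then
\begin{equation}\label{structure}
d\eta=ds\wedge\eta,\qquad d\xi_j=-\mu_j\,ds\wedge\xi_j,
\end{equation}
where $\mu_1=1$ and $\mu_j=0$ for $j\geq 2$.

Let $y=(y_1,\ldots,y_k)$ be coordinates on $\R^k$. Given a constant $c>0$, put
$$
b_j=(c-\mu_j)y_j,\qquad \zeta_j=dy_j-b_j\,ds,
$$
and define an almost complex structure $J=J_c$ on $Y\times\R^k$ by the $(1,0)$-coframe
\begin{equation}\label{J}
\varphi^0=ds+i\eta,\qquad \varphi^j=\zeta_j+i\xi_j,\quad 1\leq j\leq k.
\end{equation}
The $(0,2)$-part of $d\varphi^j$ is $\frac c4\,\overline{\varphi}^0\wedge\overline{\varphi}^j$, so $J$ is not integrable. Nevertheless it has many closed invariant forms. For a function $u=u(y)$, set
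$$
h=b\cdot\nabla u-cu,\qquad \lambda_u=h\,\eta+\sum_j\partial_ju\;\xi_j,\qquad \omega_u=d\lambda_u.
$$
\begin{lemma}\label{invariant}
The form $\omega_u$ is $J$-invariant. It is given by \eqref{matrix}, with matrix
$$
G(u)=\begin{pmatrix}h+b\cdot\nabla h&\nabla h^T\\ \nabla h&D^2u\end{pmatrix}.
$$
\end{lemma}
\begin{proof}
Using \eqref{structure} and substituting $dy_j=\zeta_j+b_j\,ds$, we obtain
\begin{align*}
\omega_u={}&(h+b\cdot\nabla h)\,ds\wedge\eta+\sum_j\partial_jh\;\zeta_j\wedge\eta\\
&+\sum_j\Big(\sum_ib_i\,\partial_i\partial_ju-\mu_j\partial_ju\Big)ds\wedge\xi_j+\sum_{i,j}\partial_i\partial_ju\;\zeta_i\wedge\xi_j.
\end{align*}
On the other hand, differentiating $h$ gives
\begin{equation}\label{gradient}
\partial_jh=\sum_ib_i\,\partial_i\partial_ju-\mu_j\partial_ju,
\end{equation}
and the lemma follows.
\end{proof}
\begin{definition}
A $\mathcal{C}^2$ function $u$ is said to be {\em admissible} if $G(u)$ is positive definite.
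\end{definition}
For smooth $u$ this means that $\omega_u$ is an almost K\"ahler form, and the Calabi-Yau equation prescribes $\det G(u)$. Admissible functions are convex. At $y=0$ the upper left entry of $G(u)$ is $-cu(0)$, so that
\begin{equation}\label{negative}
u(0)<0\quad\text{whenever $u$ is admissible at the origin.}
\end{equation}
Geometrically, $-cu(0)\,ds\wedge\eta$ is the area form of the $J$-holomorphic leaves tangent to $\partial_s,\partial_\theta$ in $Y\times\{0\}$.

Let $P=(b\;\;I)$, a $k\times n$ matrix of rank $k$, and let $E$ be the $n\times n$ matrix whose only non zero entry is $E_{00}=1$. By \eqref{gradient}, the linear operator $G$ has the form
\begin{equation}\label{operator}
G(w)=P^T\,D^2w\,P+(\text{terms linear in }\nabla w)-cw\,E.
\end{equation}
\begin{lemma}\label{comparison}
Let $u$ and $v$ be admissible on an open subset of $\R^k$.
\begin{enumerate}
\item[(I)] If $\det G(v)\geq\det G(u)$, then $v-u$ has no positive local maximum.
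\item[(II)] The linearization of $\log\det G$ at $u$ is elliptic, and its coefficient of order zero is negative.
\end{enumerate}
\end{lemma}
\begin{proof}
(I) At a positive local maximum of $w=v-u$, formula \eqref{operator} gives $G(w)\leq -cwE$. Hence $0<G(v)\leq G(u)$ and $G(v)\neq G(u)$, which implies $\det G(v)<\det G(u)$.

(II) The linearization is $w\mapsto\tr(G(u)^{-1}G(w))$. Its leading coefficients form the positive definite matrix $PG(u)^{-1}P^T$, and its coefficient of order zero is $-c\,(G(u)^{-1})_{00}$.
\end{proof}
In particular, on a bounded smooth domain the Dirichlet problem for $\det G(u)=f$ has at most one admissible solution, and the implicit function theorem in $\mathcal{C}^{2,\alpha}$ applies to it.

The determinant is best computed after a Legendre transform.
\begin{lemma}\label{legendre}
Let $u$ be smooth with $D^2u>0$. Take $p=\nabla u$ as coordinates and let $\Psi(p)=p\cdot y-u$, so that $y=\nabla\Psi$. Then
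$$
h=c\Psi-p_1\frac{\partial\Psi}{\partial p_1},\qquad
\det G(u)=\frac{1}{\det D^2\Psi}\,\frac{\partial(p_1h)}{\partial p_1},
$$
and $u$ is admissible if and only if $\partial(p_1h)/\partial p_1>0$.
\end{lemma}
\begin{proof}
The first formula is the definition of $h$. By \eqref{gradient},
$$
\big(b-(D^2u)^{-1}\nabla h\big)_j=p_1\big((D^2u)^{-1}\big)_{j1}=p_1\frac{\partial y_j}{\partial p_1}.
$$
Therefore the Schur complement of $D^2u$ in $G(u)$ is
$$
h+\nabla h\cdot\big(b-(D^2u)^{-1}\nabla h\big)=h+p_1\frac{\partial h}{\partial p_1}.
$$
Since $D^2\Psi=(D^2u)^{-1}$, both remaining claims follow.
\end{proof}

In the rest of this section we take $c=5$, and $B_r\subset\R^k$ is the closed ball of radius $r$ about the origin. For $\eps\geq0$, let $\phi_\eps$ be the Legendre transform of
$$
\Psi_\eps(p)=\tfrac14Q^2,\qquad Q=|p|^2+\eps^2.
$$
For $\eps>0$ the function $\phi_\eps$ is smooth, while
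$$
\phi_0(y)=\tfrac34|y|^{4/3}.
$$
As $\eps\to0$ we have $\phi_\eps\to\phi_0$ uniformly on $B_1$, and smoothly away from the origin.
\begin{lemma}\label{barrier}
The function $\phi_\eps$ is admissible on $\R^k$ for $\eps>0$, and $\phi_0$ is admissible on $\R^k\setminus\{0\}$. If $n\geq3$, then $\det G(\phi_0)\geq\frac5{12}$ on $B_1\setminus\{0\}$.
\end{lemma}
\begin{proof}
We have $y=Qp$ and $h=\frac54Q^2-Qp_1^2$. Wherever $Q>0$, the matrix $D^2\Psi_\eps=QI+2pp^T$ is positive definite, and Lemma \ref{legendre} gives
\begin{equation}\label{lower}
\det G(\phi_\eps)=\frac{\frac54Q^2+2p_1^2(Q-p_1^2)}{Q^{k-1}(Q+2|p|^2)}\geq\frac5{12}\,Q^{2-k}.
\end{equation}
For $\eps=0$ we have $Q=|y|^{2/3}\leq 1$ on $B_1$, and $k\geq2$ when $n\geq3$.
\end{proof}
Thus $\phi_0$ violates \eqref{negative}, although its determinant stays away from zero. This is what forces solutions to degenerate.

\begin{theorem}\label{local}
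Let $n\geq3$. There exist smooth admissible functions $v,U_1,U_2,\ldots$ on $B_1$, all equal to $\phi_0$ for $|y|\geq\frac34$, such that
\begin{enumerate}
\item[(I)] $\det G(U_i)$ converges in $\mathcal{C}^\infty(B_1)$ to a positive function;
\item[(II)] $\max|D^2U_i|\to\infty$;
\item[(III)] $G(U_i)$ does not converge in $L^1$ to a smooth positive definite matrix valued function.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $0<\rho<\frac18$ be a constant to be fixed below. Let $0\leq\chi\leq1$ be a cutoff function supported in $B_\rho$ and equal to $1$ near the origin. For small $\eps>0$ the smooth function
$$
v=\chi\phi_\eps+(1-\chi)\phi_0
$$
is admissible and satisfies $|v-\phi_0|\leq\rho$. Define smooth positive functions on $B_1$ by
$$
f_0=\det G(v),\qquad f_1=\tfrac5{12}\chi+(1-\chi)\det G(\phi_0),\qquad f_t=f_0^{1-t}f_1^{t}.
$$
Outside $B_\rho$ they all agree with $\det G(\phi_0)$, and $f_1\leq\det G(\phi_0)$ on $B_1\setminus\{0\}$ by Lemma \ref{barrier}. Let $I$ be the set of $t\in[0,1]$ for which the problem
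\begin{equation}\label{dirichlet}
\left\{\begin{array}{ll}
\det G(u)=f_t&\text{in }B_1\\[3pt]
u=\frac34&\text{on }\partial B_1
\end{array}\right.
\end{equation}
has an admissible solution $u^t\in\mathcal{C}^{2,\alpha}(B_1)$. Such a solution is smooth in the interior. The set $I$ is open by Lemma \ref{comparison}, and it contains $0$, with $u^0=v$.
\vskip.2truecm\noindent
{\em Step 1: $1\notin I$, and $|u^t-\phi_0|\leq\rho$ for all $t\in I$.}
Let $t\in I$, $t>0$, and put $v^t=(1-t)v+t\phi_0$. Away from the origin $v^t$ is admissible, and $\det G(v^t)\geq f_t$ by the concavity of $\log\det$. By Lemma \ref{comparison}, the function $w=v^t-u^t$ has no positive local maximum in $\{0<|y|<1\}$. It has no local maximum at the origin either, because
$$
w(y)+w(-y)-2w(0)=\tfrac32\,t\,|y|^{4/3}+O(|y|^2).
$$
Since $w=0$ on $\partial B_1$, we conclude that
$$
u^t\geq v^t\geq\phi_0-\rho.
$$
For $t=1$ this would give $u^1(0)\geq\phi_0(0)=0$, contradicting \eqref{negative}. Hence $1\notin I$.

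By convexity and \eqref{negative} we also have $u^t\leq\frac34|y|$, so $u^t-\phi_0\leq\rho$ on $B_\rho$. Outside $B_\rho$ the functions $u^t$ and $\phi_0$ solve the same equation, and they agree on $\partial B_1$. Lemma \ref{comparison} extends the upper bound to all of $B_1$.
\vskip.2truecm\noindent
{\em Step 2: given $\delta>0$, if $\rho$ is small enough then}
\begin{equation}\label{outer}
\Vert u^t-\phi_0\Vert_{\mathcal{C}^{2,\alpha}(\{1/4\leq|y|\leq1\})}\leq\delta\qquad\text{\em for all }t\in I.
\end{equation}
Let $\det_+$ be equal to the determinant on positive definite matrices and to zero on all other symmetric matrices. It is continuous and non decreasing. On $\{\frac18\leq|y|\leq\frac78\}$ the difference $w=u^t-\phi_0$ solves
$$
\det\nolimits_+\big(G(\phi_0)+G(w)\big)-\det G(\phi_0)=0.
$$
This equation does not depend on $\rho$ or $t$, and by \eqref{operator} it satisfies the assumptions of Theorem \ref{savin}. In view of Step 1, the $\mathcal{C}^{2,\alpha}$ norm of $w$ on $\{\frac14\leq|y|\leq\frac34\}$ tends to zero with $\rho$, uniformly in $t$.

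In particular, on the boundary of the annulus $\{\frac12\leq|y|\leq1\}$ the values of $u^t$ are $\mathcal{C}^{2,\alpha}$-close to those of $\phi_0$. The implicit function theorem provides an admissible solution of $\det G(u)=\det G(\phi_0)$ on this annulus, which is $\mathcal{C}^{2,\alpha}$-close to $\phi_0$ and has the same boundary values as $u^t$. By uniqueness it is $u^t$. This proves \eqref{outer}.

Now let $\psi$ be a cutoff function equal to $1$ on $B_{1/2}$ and supported in $B_{3/4}$, and set
$$
U^t=\psi u^t+(1-\psi)\phi_0.
$$
We fix $\delta$, and then $\rho$, so small that \eqref{outer} implies $G(u^t)\geq\frac12G(\phi_0)$ and $G(U^t)\geq\frac12G(\phi_0)$ for $|y|\geq\frac14$. Then $U^t$ is smooth and admissible on $B_1$.
\vskip.2truecm\noindent
{\em Step 3: the limit.}
Let $t_*\in(0,1]$ be the smallest element of $[0,1]\setminus I$, and take $t_i\uparrow t_*$. By \eqref{outer} and Schauder estimates, all derivatives of $u^{t_i}$ are uniformly bounded on $\{\frac13\leq|y|\leq\frac45\}$. By convexity and \eqref{outer}, the gradients are uniformly bounded on $B_1$. Passing to a subsequence, $u^{t_i}$ converges to a function $u^*$ uniformly on $B_1$, in $\mathcal{C}^2$ on $\{|y|\geq\frac14\}$, and smoothly on $\{\frac13\leq|y|\leq\frac45\}$. Put $U_i=U^{t_i}$. Since $\det G(U_i)=f_{t_i}$ on $B_{1/2}$, statement (I) holds.

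On $\{|y|\geq\frac14\}$ the function $u^*$ is an admissible $\mathcal{C}^{2,\alpha}$ solution of \eqref{dirichlet} for $t=t_*$. As $t_*\notin I$, it cannot also be a smooth admissible solution in the interior of $B_{1/2}$. We show that it would be one if (II) or (III) failed.

Suppose that $D^2U_i$ is bounded along a subsequence. Then on $B_{1/2}$ the matrices $G(u^{t_i})$ are bounded, with determinants bounded below, so their eigenvalues lie in a compact interval of $(0,\infty)$. Choose a smooth concave function $g$ on $\R$ which equals $\log$ on this interval and whose derivative lies between two positive constants. The equation becomes $\tr g(G(u^{t_i}))=\log f_{t_i}$, which is concave in the second derivatives and uniformly elliptic. The Evans-Krylov theorem \cite[Theorem 17.14]{GT} and Schauder estimates give smooth convergence in the interior of $B_{1/2}$, a contradiction. This proves (II).

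Finally, suppose that $G(U_i)$ converges in $L^1$ to a smooth positive definite matrix. On $B_{1/2}$ the limit is $G(u^*)$ in the sense of distributions, and its determinant is $f_{t_*}$. It contains $D^2u^*$ as a block, so $u^*$ is smooth there. This is again a contradiction, and (III) follows.
\end{proof}

\section{Unbounded families of solutions on compact symplectic manifolds of dimension at least $6$}
We now transplant the forms of Theorem \ref{local} into an arbitrary symplectic manifold. Let $W=\Sigma\times\R$, with coordinate $q$ on the second factor and with the symplectic form of \cite{Ge,Mi},
$$
\omega_W=d(\eta+q\,\xi_1)=ds\wedge\eta+(dq-q\,ds)\wedge\xi_1.
$$
Let $\Phi_\tau$ be the flow of $\partial_s$ on $\Sigma$, and write $x'=(x_2,\ldots,x_k)$, $p'=(p_2,\ldots,p_k)$. Given functions $h>0$ and $p_1,\ldots,p_k$ of $y$, consider the map with values in $W\times T^*\T^{k-1}$ defined by
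\begin{equation}\label{theta}
\Theta(z,x',y)=\big(\Phi_{\log h}(z),\;p_1h,\;x',\;p'\big),\qquad z\in\Sigma.
\end{equation}
Since $\eta=e^sd\theta$ and $\xi_1=e^{-s}dx_1$, we have
\begin{equation}\label{pullback}
\Theta^*\Big(\eta+q\,\xi_1+\sum_{j\geq2}p_j\,dx_j\Big)=h\,\eta+\sum_{j\geq1}p_j\,\xi_j.
\end{equation}
The map $\Theta$ is an embedding as soon as $y\mapsto(p_1h,p')$ is an embedding.

\begin{lemma}\label{codim2}
For a sufficiently small disc $D\subset\R^2$, the product of $(\Sigma\times[-1,1],\omega_W)$ with $D$ embeds symplectically in $\R^6$.
\end{lemma}
\begin{proof}
The closed orientable $3$-manifold $\Sigma$ embeds in $\R^5$, see \cite{Hi}. The normal bundle is an oriented plane bundle with zero Euler class, hence trivial. We may therefore identify $W\times\R^2=\Sigma\times\R^3$ with an open subset of $\R^6$, preserving orientations.

This open set carries the product symplectic form and the standard one. Both have zero first Chern class, because both admit global symplectic frames. They are sections of a bundle whose fibre is homotopy equivalent to $\mathrm{SO}(6)/\mathrm{U}(3)=\C P^3$. As $\pi_1(\C P^3)=\pi_3(\C P^3)=0$, the only obstruction to a homotopy between them lies in $H^2(\Sigma;\Z)$, and twice this obstruction is the difference of the Chern classes. Since $\det(A-I)=-1$, the group $H^2(\Sigma;\Z)\simeq H_1(\Sigma;\Z)\simeq\Z$ has no torsion. Thus the two forms are homotopic through non degenerate forms.

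It follows that the inclusion $W\times\{0\}\subset\R^6$ satisfies the assumption of Theorem \ref{gromov}, and so $W$ embeds symplectically in $\R^6$. The symplectic normal bundle has rank two and first Chern class $-c_1(TW)=0$, so it is trivial. The symplectic neighbourhood theorem, applied over $\Sigma\times[-1,1]$, completes the proof.
\end{proof}

\begin{lemma}\label{embedding}
Let $n\geq3$ and let $v$ be as in Theorem \ref{local}. Given a ball in $\R^{2n}$, there is $\kappa>0$ such that $(Y\times B_1,\kappa\,\omega_v)$ embeds symplectically in it.
\end{lemma}
\begin{proof}
The function $v$ has positive definite Hessian, and $\nabla v=y$ on $\partial B_1$. Hence $p=\nabla v$ is a diffeomorphism of $B_1$. By Lemma \ref{legendre} we have $\partial(p_1h)/\partial p_1>0$. This implies that $h>0$ and that $y\mapsto(p_1h,p')$ is an embedding.

Apply \eqref{theta} to the functions $\kappa h$ and $\kappa p$. By \eqref{pullback} we obtain a symplectic embedding of $(Y\times B_1,\kappa\,\omega_v)$ in $W\times T^*\T^{k-1}$. Given $0<\delta<1$, for small $\kappa$ the image is contained in
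$$
(\Sigma\times[-1,1])\times\big(\R/\Z\times(-\delta,\delta)\big)^{n-2}.
$$
Each annulus factor embeds symplectically in a disc of area $3\delta$. For small $\delta$, Lemma \ref{codim2} then gives an embedding in $\R^6\times\R^{2n-6}$. Composing with a homothety, which only decreases $\kappa$, and with a translation, we can make the compact image lie in the given ball.
\end{proof}

\begin{theorem}\label{main}
Let $(M,\Omega)$ be a compact symplectic manifold of dimension $2n\geq6$, let $J'$ be an almost complex structure compatible with $\Omega$, and let $\mathcal{U}\subset M$ be a non empty open set. Then there exist an $\Omega$-compatible almost complex structure $J$, equal to $J'$ outside $\mathcal{U}$, and $J$-compatible symplectic forms $\omega_i\in[\Omega]$, equal to $\Omega$ outside $\mathcal{U}$, such that
\begin{enumerate}
\item[(I)] $\omega_i^n$ converges in $\mathcal{C}^\infty(M)$ to a positive volume form $\sigma$;
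\item[(II)] $\Vert\omega_i\Vert_{\mathcal{C}^0}\to\infty$;
\item[(III)] equation \eqref{CY} for $\sigma$ has no smooth $J$-compatible solution.
\end{enumerate}
\end{theorem}
\begin{proof}
By Darboux's theorem and Lemma \ref{embedding}, we may regard $Y\times B_1$ as a subset of $\mathcal{U}$ on which $\Omega=\kappa\,\omega_v$. Since $v$ is admissible, the structure \eqref{J} with $c=5$ is compatible with $\Omega$. Compatible structures are sections of a bundle with contractible fibres. Hence there is an $\Omega$-compatible $J$ on $M$ which agrees with \eqref{J} on $Y\times B_{7/8}$ and with $J'$ outside $\mathcal{U}$.

The functions $U_i-v$ are supported in $B_{3/4}$, so the formula
$$
\omega_i=\Omega+\kappa\,d\lambda_{U_i-v}
$$
defines smooth closed forms on $M$ in the class $[\Omega]$. They are equal to $\kappa\,\omega_{U_i}$ on $Y\times B_1$ and to $\Omega$ outside $Y\times B_{3/4}$. By Lemma \ref{invariant} they are compatible with $J$.

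On $Y\times B_1$ the coefficients of $\omega_i$ in a fixed coframe are the entries of $\kappa\,G(U_i)$, and $\omega_i^n=n!\,\kappa^n\det G(U_i)\,dV$. Thus (I) and (II) follow from the corresponding parts of Theorem \ref{local}. If $\omega$ were a solution as in (III), then $\omega_i\to\omega$ in $L^1$ by Lemma \ref{stability}. This contradicts part (III) of Theorem \ref{local}.
\end{proof}

\begin{rem}
In dimension $6$ the collapse can also be seen in closed form, on a different model. Replace $A$ by the companion matrix of $z^3-z-1$. The mapping torus is then the $4$-manifold underlying an Inoue surface, and it carries forms with $d\eta=2\,ds\wedge\eta$ and $d\xi_j=-ds\wedge\xi_j$, $j=1,2$. The pair $(\xi_1,\xi_2)$ is defined up to a constant rotation, which we also apply to $y$. Take $c=6$ and $\mu_1=\mu_2=1$. For a function $u$ of $r=|y|$, the computation of Lemma \ref{invariant} now gives $\det G(u)=r^{-1}\big((u')^2h\big)'$. Define $u$ by
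$$
r^2=2\tau^5(\tau-\eps),\qquad u=\tfrac32\tau^4-\tfrac53\eps\tau^3,\qquad \tau\geq\eps>0.
$$
Then $u$ is smooth, $u'=r/\tau^2$ and $h=\tau^4$. Hence $\det G(u)=2$ for every $\eps$, whereas $D^2u(0)=\eps^{-2}I$.
\end{rem}

\section{$4$-dimensional examples with degenerating data}
For $n=2$ the lower bound \eqref{lower} tends to zero at the origin, and the proof of Theorem \ref{local} breaks down. In this Section we describe what the same model still gives.

Write $y=y_1$ and $\xi=\xi_1$. For a function $b=b(y)$, let $J^b$ be the almost complex structure on $\Sigma\times\R$ defined by \eqref{J} with $\zeta_1=dy-b\,ds$. For functions $h$ and $p$ of $y$, the form $\omega_{h,p}=d(h\eta+p\xi)$ is given by \eqref{matrix} with
$$
G=\begin{pmatrix}h+bh'&bp'-p\\ h'&p'\end{pmatrix}.
$$
Consequently $\omega_{h,p}^2=2(hp)'\,dV$, where $dV$ does not depend on $b$. The form is $J^b$-invariant if and only if $h'=bp'-p$, and it tames $J^b$ if and only if
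\begin{equation}\label{tame}
p'>0,\qquad (hp)'>\tfrac14(h'-bp'+p)^2.
\end{equation}

\begin{lemma}\label{cap}
If $h>0$ and $p$ are smooth on $[-a,a]$, with $hp$ odd and $(hp)'>0$, then $(\Sigma\times[-a,a],\omega_{h,p})$ embeds symplectically in a closed symplectic $4$-manifold.
\end{lemma}
\begin{proof}
The map \eqref{theta} identifies it with a region $\{|q|\leq q_0\}$ of $W$. The Liouville vector field $\partial_s+2q\,\partial_q$ points outwards along the boundary, and each boundary component has a concave filling by \cite{EH}.
\end{proof}

\begin{prop}\label{degenerate}
For every $m>1$ there exist a compact almost K\"ahler $4$-manifold $(M,J,\Omega)$ and $J$-compatible symplectic forms $\omega_\eps\in[\Omega]$ such that, as $\eps\to0$, the volume forms $\omega_\eps^2$ converge in $\mathcal{C}^\infty$ to a non negative form, while $\Vert\omega_\eps\Vert_{L^m}\to\infty$.
\end{prop}
\begin{proof}
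We use the structure $J_c$ of Section \ref{model}, with $c>2$ so large that $m(c-2)\geq c-1$. Let $u_\eps$ be the Legendre transform of $\frac1c(p^2+\eps^2)^{c/2}$. By Lemma \ref{legendre},
$$
y=p\,(p^2+\eps^2)^{c/2-1},\qquad h=\eps^2(p^2+\eps^2)^{c/2-1}.
$$
Thus $hp=\eps^2y$, so that for $\eps>0$ the function $u_\eps$ is admissible and $\det G(u_\eps)=\eps^2$. Away from $y=0$ these functions converge smoothly to $u_0=\frac{c-1}{c}|y|^{c/(c-1)}$, and $u_0''$ is not in $L^m$ near the origin.

Let $w$ be a smooth even function, vanishing on $[-1,1]$, with $w'''>0$ for $y>1$. For $y>1$ we have $yw''>w'>0$. Hence the function $h$ associated with $w$ satisfies $h'=(c-1)yw''-w'>0$ and $h>0$ there. Therefore $G(w)\geq0$ everywhere, and $G(w)>0$ for $|y|>1$.

Take an even cutoff function $\psi$, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. For $0<\eps\leq\eps_0$, with $\eps_0$ small, the function
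$$
U_\eps=\psi u_\eps+(1-\psi)u_0+w
$$
is admissible on $[-4,4]$. Its determinant is $\eps^2$ on $[-1,1]$, so $\det G(U_\eps)$ converges smoothly on $[-4,4]$. Use Lemma \ref{cap} to embed $(\Sigma\times[-4,4],\omega_{U_{\eps_0}})$ in a closed manifold $(M,\Omega)$, extend $J_c$ to a compatible structure, and set $\omega_\eps=\Omega+d\lambda_{U_\eps-U_{\eps_0}}$. The $L^m$ norms diverge by Fatou's lemma.
\end{proof}

\begin{prop}\label{sobolev}
There exist a compact symplectic $4$-manifold $(M,\Omega)$, a smooth positive volume form $\sigma$, smooth almost complex structures $J_\eps$ and $J_\eps$-compatible solutions $\omega_\eps$ of \eqref{CY} such that, as $\eps\to0$,
\begin{enumerate}
\item[(I)] $J_\eps$ converges in $W^{1,m}$, for all $m<\infty$, to an almost complex structure tamed by $\Omega$;
\item[(II)] $\Vert\omega_\eps\Vert_{L^m}\to\infty$ for all $m>1$.
\end{enumerate}
\end{prop}
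\begin{proof}
Let $a=10^{-2}$ and work on $|y|\leq3a$. Let $\chi\geq0$ be an even cutoff function, equal to $1$ on $[-a,a]$ and supported in $[-2a,2a]$. For small $\eps\geq0$ put
$$
r=\sqrt{y^2+\eps^2\chi},\quad L=\log\frac1r,\quad h_\eps=rL,\quad p_\eps=\frac{y}{h_\eps},\quad b_\eps=\frac{h_\eps'+p_\eps}{p_\eps'}.
$$
On $[-a,a]$ we compute
$$
p_\eps'=\frac{y^2+\eps^2L}{r^3L^2},\qquad
b_\eps=y\,R,\qquad R=\frac{(L^3-L^2+L)\,r^2}{y^2+\eps^2L}.
$$
For $\eps=0$ these formulas hold for all $y\neq0$, and the convergence as $\eps\to0$ is smooth there. So for small $\eps>0$ we have $p'_\eps>0$ everywhere. The form $\omega_\eps=\omega_{h_\eps,p_\eps}$ is then compatible with $J_\eps=J^{b_\eps}$, and $\omega_\eps^2=2\,dV$.

On $[-a,a]$ we have $R\leq L^3$, and $yR'/R$ is uniformly bounded. Hence $|b_\eps'|\leq C\log^3(1/|y|)$, and $b_\eps\to b_0$ in every $W^{1,m}$ by dominated convergence. On the other hand $p_0'=1/(|y|\log^2|y|)$ is not in $L^m$ for any $m>1$, which gives (II).

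It remains to find $\Omega$. For a small constant $\gamma>0$, the pair $(h_0+\gamma\chi,p_0)$ satisfies \eqref{tame} with $b=b_0$ at all $y\neq0$. We modify it on a short interval $[-\tau,\tau]$. There we replace $p_0$ by a smooth odd continuation $\tilde p$ with $\tilde p'\geq1$, and we continue $h_0+\gamma\chi$ as the even solution $\tilde h$ of $\tilde h'=b_0\tilde p'-\tilde p$. The oscillation of $\tilde h$ on $[-\tau,\tau]$ is at most $(\max|b_0|+\tau)\,p_0(\tau)$, which tends to zero with $\tau$. Since $b_0\tilde p\geq0$, for small $\tau$ we get on this interval
$$
(\tilde h\tilde p)'=\tilde p'(\tilde h+b_0\tilde p)-\tilde p^2\geq\tfrac12\gamma-p_0(\tau)^2>0.
$$
Thus $(\tilde h,\tilde p)$ is a $\mathcal{C}^1$ pair satisfying \eqref{tame}, and this open condition persists after an even smoothing of $\tilde h$ near $[-\tau,\tau]$.

Set $\Omega=\omega_{\tilde h,\tilde p}$ and apply Lemma \ref{cap}. For $|y|\geq2a$ we have $(h_\eps,p_\eps)=(\tilde h,\tilde p)$ and $b_\eps=b_0$. So we may extend $\omega_\eps$ by $\Omega$, and $J_\eps$ by a fixed $\Omega$-compatible structure. Then $[\omega_\eps]=[\Omega]$, and $\sigma=\omega_\eps^2$ does not depend on $\eps$.
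\end{proof}

\begin{rem}
By these two Propositions, any proof of Donaldson's conjecture in dimension $4$ has to use both a positive lower bound for $\sigma$ and more than $L^m$ control, $m<\infty$, of the first derivatives of $J$. By Theorem \ref{main}, it also has to use the dimension in an essential way.
\end{rem}

\end{document}
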